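\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calD}{\mathcal D}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\calW}{\mathcal W}
\newcommand{\calX}{\mathcal X}
\DeclareMathOperator{\Supp}{Supp}
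\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\title{Boundedness of degenerations of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The log terminal degenerations of $\PP^n$ are unbounded for every $n \ge 2$. We show that a set of log terminal degenerations of $n$-dimensional Fano manifolds is bounded if and only if the degrees of their prime divisors are bounded away from zero. In particular, the degenerations that are smooth in codimension three, or $\Q$-factorial and smooth in codimension two, form a bounded family. No bound on discrepancies is assumed. The main tool is a version of Matsusaka's big theorem for ample Weil divisors. We give applications to smooth limits of hypersurfaces and to the classification of degenerations of $\PP^3$.
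\end{abstract}

\maketitle

\section{Introduction}

This paper determines when the log terminal degenerations of a Fano manifold form a bounded family. These degenerations occur as ambient spaces on the boundary of the moduli spaces of plane curves \cite{hacking} and of surfaces in $\PP^3$ \cite{dev}. For $\PP^2$, they are the planes $\PP(\alpha^2,\beta^2,\gamma^2)$ with $\alpha^2+\beta^2+\gamma^2 = 3\alpha\beta\gamma$ and their partial smoothings \cite{manetti, hp}, so they are unbounded. DeVleming constructed two infinite families of degenerations of $\PP^3$ and raised the problem of finding all of them \cite{dev}. The answer is known for threefolds with canonical singularities \cite{adl, hope}. Beyond that case there are many examples \cite{dlt} and few general constraints. Boundedness of $\epsilon$-lc Fano varieties \cite{bab} does not apply, because the discrepancies of a degeneration can be arbitrarily close to $-1$.

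The unbounded families just mentioned are all singular in codimension two. Our first result says that, for $\Q$-factorial varieties, this is unavoidable. Throughout, a degeneration is $\Q$-Gorenstein with ample anticanonical divisor (Definition \ref{def:degeneration}).

\begin{theorem}\label{thm:main}
Fix $n \ge 2$. The degenerations $X$ of $n$-dimensional Fano manifolds that satisfy one of the following conditions form a bounded family:
\begin{enumerate}[(a)]
\item $X$ is klt and smooth in codimension $3$,
\item $X$ is klt, $\Q$-factorial, and smooth in codimension $2$, or
\item $n \ge 4$ and $X$ has isolated log canonical singularities.
\end{enumerate}
\end{theorem}

For instance, when $n \ge 4$, the log canonical degenerations of $\PP^n$ with isolated singularities fall into finitely many families. We can also allow singularities in codimension two, provided that they are controlled.

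\begin{theorem}\label{thm:index}
Fix $n \ge 2$ and $r \ge 1$. Consider the klt degenerations $X$ of $n$-dimensional Fano manifolds such that, for every Weil divisor $G$ on $X$, the divisor $rG$ is Cartier in codimension $2$ and $G$ is $\Q$-Cartier in codimension $3$. These varieties form a bounded family.
\end{theorem}

Thus a set of $\Q$-factorial klt degenerations is bounded as soon as its transversal surface singularities belong to a finite list. Both theorems come from a criterion in which smoothability plays no role.

\begin{theorem}\label{thm:criterion}
Fix positive integers $n$ and $a$ and a function $h$. Let $\mathcal P$ be a set of pairs $(X,L)$, where $X$ is a projective klt $n$-fold, $L$ is an ample $\Q$-Cartier $\Z$-divisor, $aL - K_X$ is ample, and $h^0(X,mL) = h(m)$ for all $m \ge 0$. The following are equivalent:
\begin{enumerate}[(a)]
\item There is an $m > 0$ such that $mL$ is a very ample Cartier divisor for all $(X,L) \in \mathcal P$.
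\item There is an $\epsilon > 0$ such that $L^{n-1}\cdot G \ge \epsilon$ for all $(X,L) \in \mathcal P$ and all prime divisors $G \subset X$.
\end{enumerate}
In particular, a set of klt degenerations of $n$-dimensional Fano manifolds is bounded if and only if the numbers $(-K_X)^{n-1}\cdot G$ are bounded away from zero.
\end{theorem}

Condition (b) involves only divisors on $X$. It places no condition on exceptional divisors over $X$ or on subvarieties of higher codimension. One step of the proof does not use (b) at all, so it also applies to the unbounded families.

\begin{theorem}\label{thm:birational}
For each $n$ there is an $m > 0$ such that $|-mK_X|$ defines a birational map for every klt degeneration $X$ of an $n$-dimensional Fano manifold.
\end{theorem}

Next, we return to moduli of hypersurfaces. Mori showed that hypersurfaces of composite degree have smooth limits that are not hypersurfaces, and asked whether this can happen for prime degree in dimension at least three \cite{mori}; see \cite{os} for threefolds of degree $5$ and $7$. For plane curves it happens whenever the degree is a Markov number greater than $2$, and the limit curve lies on a klt degeneration of $\PP^2$ \cite{ds}. In higher dimensions, we show that this construction can work for only finitely many primes. The statement uses the H-stable pairs of \cite{dev}.

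\begin{theorem}\label{thm:smoothlimits}
For each $n \ge 4$ there is an integer $N > 0$ with the following property. Let $d > n+1$ be prime to $N$, and let $(X,D)$ be an H-stable limit of smooth hypersurfaces of degree $d$ in $\PP^n$. If $D$ is smooth, then $X \cong \PP^n$ and $D$ is a hypersurface of degree $d$.
\end{theorem}

This does not settle Mori's question, since a smooth limit of hypersurfaces need not be the divisor of the H-stable limit. Finally, for $\PP^3$ we determine the varieties in Theorem \ref{thm:main}(b).

\begin{theorem}\label{thm:P3}
A $\Q$-factorial klt degeneration of $\PP^3$ with isolated singularities is isomorphic to $\PP^3$.
\end{theorem}

\subsection{A map of this paper.}
Section \ref{sec:degenerations} discusses earlier work and sets up definitions. In Section \ref{sec:birational}, we use vanishing theorems to obtain effective birationality from the Hilbert function. Section \ref{sec:bounded} proves Theorem \ref{thm:criterion} by showing that a limit of section rings is finitely generated. In Section \ref{sec:degrees}, we use the topology of a smoothing to bound degrees of divisors from below, and deduce Theorems \ref{thm:main} and \ref{thm:index}. Section \ref{sec:Pn} specializes to $\PP^n$. It contains the proofs of Theorems \ref{thm:smoothlimits} and \ref{thm:P3} and examples illustrating the hypotheses.

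\section{Degenerations and polarized varieties}\label{sec:degenerations}

We work over $\C$, except where a larger field is introduced in Section \ref{sec:bounded}, and we follow \cite{km} for singularities. A property holds \emph{in codimension $c$} if it holds outside a closed subset of codimension at least $c+1$.

\subsection{Previous work}

Matsusaka proved that smooth polarized varieties with a given Hilbert polynomial are bounded \cite{mat72}. Koll\'ar and Matsusaka extended this to classes of singular varieties \cite{kol85, mat86}. In these results the polarization is Cartier, so condition (b) of Theorem \ref{thm:criterion} is automatic. For a degeneration of a Fano manifold, the Cartier index of the polarization is exactly what has to be bounded.

Fano manifolds of a given dimension are bounded by \cite{kmm}. Birkar proved effective birationality and boundedness for $\epsilon$-lc Fano varieties \cite{birkar, bab}, and Jiang proved boundedness when the volume and the $\alpha$-invariant are bounded below \cite{jiang}. The hypotheses of Birkar and Jiang concern all divisors over $X$, and our proofs do not use their results. Boundedness of H-stable pairs \cite{dev} holds for one degree $d$ at a time, whereas Theorem \ref{thm:main} bounds ambient spaces for all $d$ at once.

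The use of ultraproducts to obtain uniform bounds goes back at least to van den Dries and Schmidt \cite{vdds}, and was brought to birational geometry by de Fernex and Musta\c{t}\u{a} \cite{dfm}. Because we use it, the bounds in Theorems \ref{thm:main}--\ref{thm:criterion} and \ref{thm:smoothlimits} are not effective. Lemma \ref{lem:divisorial} adapts Zariski's procedure for reaching a divisor by blowing up its centers; see \cite[Lemma 2.45]{km}.

\subsection{Definitions}

A \emph{polarized variety} $(X,L)$ is a normal projective variety with an ample $\Q$-Cartier $\Z$-divisor. We write
\[ R(X,L) = \bigoplus_{m \ge 0} H^0(X,mL), \qquad h(m) = h^0(X,mL), \qquad \deg G = L^{n-1}\cdot G, \]
where $n = \dim X$ and $G$ is a Weil divisor. We call $h$ the \emph{Hilbert function}; it determines $L^n$. The rational map defined by $|mL|$ is denoted by $\phi_m$.

A set of polarized $n$-folds is \emph{bounded} if $L^n$ is bounded and $mL$ is a very ample Cartier divisor for some fixed $m$. Its members then occur as fibers of a single projective morphism over a base of finite type. Fano varieties are polarized by $-K_X$ unless we say otherwise.

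\begin{definition}\label{def:degeneration}
A normal projective variety $X$ is a \emph{degeneration of a Fano manifold} if it is the fiber over $0$ of a flat projective morphism $\calX \to T$ to a smooth pointed curve, such that the other fibers are smooth and $-K_\calX$ is $\Q$-Cartier and ample over $T$.
\end{definition}

The next definition lets us treat klt singularities and isolated log canonical singularities together.

\begin{definition}\label{def:admissible}
A polarized variety $(X,L)$ is \emph{$a$-admissible} if $K_X$ is $\Q$-Cartier, $aL - K_X$ is ample, and there is a divisor $\Sigma \in |aL|$ such that, for every resolution $\pi: Y \to X$, all coefficients of $K_Y - \pi^*K_X + \pi^*\Sigma$ are greater than $-1$.
\end{definition}

If $X$ is klt, every $\Sigma \in |aL|$ has this property.

\begin{lemma}\label{lem:hilbert}
Let $X$ be a log canonical degeneration of an $n$-dimensional Fano manifold, with total space $\calX$.
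\begin{enumerate}[(a)]
\item If $\calL$ is a $\Z$-divisor on $\calX$ that is $\Q$-linearly equivalent to a positive multiple of $-K_\calX$, then the Hilbert function of $(\calX_t, \calL_t)$ is independent of $t$.
\item The Hilbert function of $(X,-K_X)$ belongs to a finite set depending only on $n$.
\item If $X$ is klt or has isolated singularities, then $(X,-K_X)$ is $a$-admissible for some $a$ depending only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By inversion of adjunction \cite[Theorem 4.9]{kollar}, the pair $(\calX,X)$ is log canonical. As $X$ is Cartier and $\calX \setminus X$ is smooth, $\calX$ is klt. Hence $\calO_\calX(m\calL)$ is Cohen--Macaulay \cite[Corollary 5.25]{km}, and so it restricts to $\calO_X(m\calL_0)$. For $m \ge 0$, its higher direct images on $T$ vanish by Kawamata--Viehweg vanishing. Cohomology and base change gives (a), and (b) follows from \cite{kmm}.

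For (c), use (b) to choose $a$ with $h^0(X,-aK_X) \ge 2$ for every $X$. The non-klt locus of $X$ is connected, because $-K_X$ is ample \cite[Theorem 17.4]{flips}. Under our hypotheses it is therefore empty or a single point, and we take $\Sigma \in |-aK_X|$ containing it.
\end{proof}

\section{Effective birationality}\label{sec:birational}

\begin{theorem}\label{thm:bir}
Given $n$, $a$, and $h$, there is an $m > 0$ such that $\phi_m$ is birational onto its image for every $a$-admissible polarized $n$-fold with Hilbert function $h$.
\end{theorem}

The idea is as follows. If $\phi_b$ and $\phi_m$ have images of the same dimension, then the degree of $\phi_m$ along a curve in the image is at most linear in $m$, with a constant that can be read off from $h$. If that dimension is less than $n$, there are then too few sections.

We fix some notation for the section. Let $(X,L)$ be $a$-admissible, let $b > 0$ satisfy $h(b) > 0$, and let $m$ be a positive multiple of $b$. Choose a resolution $\pi: Y \to X$ such that
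\[ \pi^*(bL) = M + F', \qquad \pi^*(mL) = N + F, \]
where $|M|$ and $|N|$ are the moving parts and are base point free, and the effective $\Q$-divisors $F'$ and $F$ are the fixed parts. We may assume that $\Supp F$ together with the exceptional locus is a simple normal crossing divisor, and that $\pi_*K_Y = K_X$. Define
\[ P = \pi^*(aL - K_X) + \tfrac{b}{m}N = \pi^*\big((a+b)L - K_X\big) - \tfrac{b}{m}F, \qquad \Theta = K_Y + \lceil P \rceil. \]
The fractional part of $P$ has simple normal crossing support. Let $s$ be the dimension of the image of $\phi_b$. For $0 \le j \le s$, let $Y_j$ be the intersection of $j$ general members of $|M|$.

\begin{lemma}\label{lem:theta}
The divisor $\Theta$ has the following properties.
\begin{enumerate}[(a)]
\item $|\Theta| \ne \emptyset$.
\item $h^0(Y,\Theta + jM) \le h(a + (j+1)b)$ for $j \ge 0$.
\item The restriction $H^0(Y,\Theta + jM) \to H^0(Y_j, \Theta + jM)$ is surjective for $0 \le j \le s$.
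\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Sigma$ as in Definition \ref{def:admissible} and any $\Gamma \in |bL|$. Since $\frac{m}{b}\Gamma \in |mL|$, we have $\pi^*\Gamma \ge \frac{b}{m}F$. Therefore
\[ \Theta \sim \big\lceil (K_Y - \pi^*K_X + \pi^*\Sigma) + (\pi^*\Gamma - \tfrac{b}{m}F) \big\rceil \ge 0, \]
which is (a). Part (b) holds because $\pi_*(\Theta + jM) \le (a + (j+1)b)L$.

Each $Y_i$ is smooth, is transverse to the fractional part of $P$, and has no component in the exceptional locus. So $P$ is nef and big on each component of $Y_i$. For $i < j$, adjunction gives
\[ (\Theta + (j-1)M)|_{Y_i} \sim K_{Y_i} + \lceil P|_{Y_i} \rceil + (j-1-i)M|_{Y_i}, \]
and $H^1$ of this divisor is zero by Kawamata--Viehweg vanishing. Hence sections of $\Theta + jM$ lift from $Y_{i+1}$ to $Y_i$, proving (c).
\end{proof}

\begin{lemma}\label{lem:growth}
Suppose that the image of $\phi_m$ also has dimension $s$, and let $c = h(a+sb)+1$. Then
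\[ h(m) \le \binom{cm+s}{s}. \]
\end{lemma}

\begin{proof}
If $s = 0$, then $h(m) = 1$, so assume $s \ge 1$. Since $\phi_b$ factors through $\phi_m$, the morphism defined by $|M+N|$ has $s$-dimensional image. Let $f: Y \to S$ be its Stein factorization. Then $M \sim f^*M_S$ and $N \sim f^*N_S$ for base point free Cartier divisors $M_S$ and $N_S$, with $M_S$ big, and $h(m) = h^0(S,N_S)$. Put $e = N_S \cdot M_S^{s-1}$.

We first bound $e$. By Bertini's theorems, $Y_{s-1}$ is the preimage of a smooth irreducible curve $C \subset S$, and $N_S \cdot C = e$. Let $u = \lfloor be/m \rfloor$, and let $\Phi_1, \dots, \Phi_u$ be general fibers of $Y_{s-1} \to C$. If $\Phi$ denotes the class of a fiber, then on $Y_{s-1}$ we have
\[ P - \sum \Phi_i \equiv \pi^*(aL - K_X) + \big(\tfrac{be}{m} - u\big)\Phi, \]
which is nef and big. The divisor $\Theta + (s-1)M$ restricts to $K_{Y_{s-1}} + \lceil P|_{Y_{s-1}} \rceil$. So Kawamata--Viehweg vanishing and Lemma \ref{lem:theta}(c) show that
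\[ H^0(Y, \Theta + (s-1)M) \to \bigoplus_{i=1}^u H^0(\Phi_i, \Theta + (s-1)M) \]
is surjective. Each summand is nonzero by Lemma \ref{lem:theta}(a), because the $\Phi_i$ are general fibers of $f$. Lemma \ref{lem:theta}(b) now gives $u \le h(a+sb)$, and so $e \le cm$.

Next, let $z \in S$ be a smooth point at which the morphism defined by $|M_S|$ is an immersion, and which lies in a finite fiber of that morphism. The intersection of $s-1$ general members of $|M_S|$ through $z$ is a curve that is smooth at $z$, with general tangent direction. Its component through $z$ has $N_S$-degree at most $e$, as $N_S$ is nef. Thus every member of $|N_S|$ has multiplicity at most $e$ at $z$. A section of $N_S$ is therefore determined by its $e$-jet at $z$, so $h(m) \le \binom{e+s}{s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bir}]
Given $b$ with $h(b) > 0$, put $c(b) = 1 + \max_{0 \le s \le n} h(a+sb)$. For divisible $m$, the function $h(m)$ grows like a positive multiple of $m^n$. So there is a multiple $b'$ of $b$, depending only on $n$, $a$, $h$, and $b$, with
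\[ h(b') > \binom{c(b)b' + n-1}{n-1}. \]
By Lemma \ref{lem:growth}, if the image of $\phi_b$ has dimension less than $n$, then the image of $\phi_{b'}$ has strictly larger dimension. Repeating this $n$ times, we find $b$ depending only on $n$, $a$, and $h$ such that $\phi_b$ is generically finite.

Now apply Lemma \ref{lem:theta} with $m = b$ and $j = n$. The scheme $Y_n$ is finite and reduced, and it contains a general fiber of the morphism defined by $|M|$. By (c), the system $|\Theta + nM|$ separates the points of this fiber. By (a), it contains the sum of $|M|$ and a fixed effective divisor. It therefore defines a birational map, and so does $|(a+(n+1)b)L|$.
\end{proof}

Theorem \ref{thm:birational} follows from Theorem \ref{thm:bir} and Lemma \ref{lem:hilbert}, by taking a common multiple of finitely many values of $m$.

\section{Boundedness}\label{sec:bounded}

The main result of this section needs no assumption on singularities beyond normality.

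\begin{theorem}\label{thm:generation}
Fix $n$, $h$, $\kappa$, and $\epsilon > 0$. There is an integer $b$ such that $R(X,L)$ is generated in degrees at most $b$ for every polarized $n$-fold $(X,L)$ satisfying the following conditions:
\begin{enumerate}[(i)]
\item the Hilbert function is $h$, and $\phi_1$ is birational onto its image,
\item $\deg K_X \le \kappa$, and
\item $\deg G \ge \epsilon$ for every prime divisor $G \subset X$.
\end{enumerate}
\end{theorem}

It suffices to show that any sequence $(X_i,L_i)$ satisfying these conditions has an infinite subsequence whose rings $R_i = R(X_i,L_i)$ are generated in bounded degree. Fix such a sequence, and let $V = L_i^n$.

We will form a limit $R$ of the rings $R_i$. Conditions (ii) and (iii) will show that $R$ is the ring of sections of a $\Q$-divisor on a quasi-projective variety. This description involves only finitely many data, so $R$ can be specialized to a single $R_i$ in all degrees at once. Finite generation then passes from $R_i$ to $R$, and from $R$ back to the sequence.

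\subsection{The limit ring}

Fix a nonprincipal ultrafilter on the set of indices. We say that a statement holds for \emph{almost all} $i$ if it holds on a member of the ultrafilter. Thus either a statement or its negation holds for almost all $i$, and a bounded sequence of integers is constant for almost all $i$. Let $k$ be the set of sequences of complex numbers modulo equality for almost all $i$. This is an algebraically closed field of characteristic zero.

Any finite collection of varieties, morphisms, divisors, rational functions, and rational forms over $k$ is defined over a finitely generated $\Q$-subalgebra $\Lambda \subset k$. Representing the generators of $\Lambda$ by sequences gives, for almost all $i$, a homomorphism $t_i: \Lambda \to \C$. Base change along $t_i$ is called \emph{specialization} and is indicated by a subscript $i$. Two sets of choices give the same specialization for almost all $i$. Every nonempty open subset of $\Spec \Lambda$ contains $t_i$ for almost all $i$. So a constructible property, such as geometric integrality or birationality, passes from $k$ to almost all specializations.

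Let $R_{i,m}$ be the degree $m$ part of $R_i$. Define $R_{[m]}$ to be the space of sequences $(y_i)$ with $y_i \in R_{i,m}$, modulo equality for almost all $i$. Then
\[ R = \bigoplus_{m \ge 0} R_{[m]} \]
is a graded domain over $k$, and $\dim_k R_{[m]} = h(m)$.

By (i) and general projection, there are $x_{0,i}, \dots, x_{n+1,i} \in R_{i,1}$, with $x_{0,i} \ne 0$, that map $X_i$ birationally onto a hypersurface $(q_i = 0) \subset \PP^{n+1}$ of degree at most $V$. These define elements $x_0, \dots, x_{n+1} \in R_{[1]}$ and an irreducible form $q$ over $k$. A form vanishes on the $x_j$ exactly when almost all of its specializations are divisible by $q_i$. Hence the $x_j$ generate a subring
\[ B = k[x_0, \dots, x_{n+1}]/(q) \subset R. \]

\begin{lemma}\label{lem:specialize}
Let $A$ be a finitely generated graded $k$-algebra with $B \subset A \subset R$. For almost all $i$, the specialization $A_i$ has the same Hilbert function as $A$, and the natural map $A_i \to R_i$ is injective. Moreover, $A$ and $B$ have the same fraction field.
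\end{lemma}

\begin{proof}
We have $\dim A = n+1$, since $B \subset A$ and $h(m) = O(m^n)$. By generic freeness and constructibility, for almost all $i$ the ring $A_i$ is a domain with the same Hilbert function as $A$. The finitely many defining relations of $A$ hold in $R_i$ for almost all $i$, which gives the map $A_i \to R_i$. Its image contains $B_i$ and so has dimension $n+1$. The kernel is therefore zero.

Now $B_i \subset A_i \subset R_i$, and $B_i$ and $R_i$ have the same fraction field. The generically finite morphism $\Spec A \to \Spec B$ has the same degree as almost all of its specializations, so it is birational.
\end{proof}

Let $K$ be the function field of $\Proj B$. Each $g \in K$ has specializations $g_i \in \C(X_i)$. Replace $L_i$ by the effective divisor $(x_{0,i} = 0)$, and divide elements of degree $m$ by $x_0^m$. By Lemma \ref{lem:specialize}, this identifies
\begin{equation}\label{eq:R}
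R_{[m]} = \{ g \in K^\times \mid \dv(g_i) + mL_i \ge 0 \text{ for almost all } i \} \cup \{0\}.
\end{equation}

\subsection{Limits of divisors}

\begin{definition}
A \emph{limit divisor} is a sequence $G = (G_i)$ of prime divisors $G_i \subset X_i$, modulo equality for almost all $i$.
\end{definition}

The following observation is the only place where (iii) is used.

\begin{lemma}\label{lem:finite}
Let $D_i$ be $\Z$-divisors on $X_i$ whose positive and negative parts have bounded degree. For each limit divisor $G$, the coefficient of $G_i$ in $D_i$ is the same integer for almost all $i$. This integer is nonzero for only finitely many $G$.
\end{lemma}

\begin{proof}
By (iii), the sum of the absolute values of the coefficients of $D_i$ is at most a constant $C$. This gives the first claim. Any finitely many distinct limit divisors have pairwise distinct terms for almost all $i$, so at most $C$ limit divisors have a nonzero coefficient.
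\end{proof}

We apply the lemma to three kinds of sequences.
\begin{itemize}
\item The divisors $L_i$ give integers $c_G \ge 0$.
\item A function $g \in K^\times$ is a quotient of two forms of some degree $e$, so the zeros and the poles of $g_i$ each have degree at most $eV$. The divisors $\dv(g_i)$ give integers $v_G(g)$. The map $v_G: K^\times \to \Z$ is a valuation over $k$, possibly the trivial one.
\item Let $\omega = g_0\, dg_1 \wedge \dots \wedge dg_n$ be a nonzero element of $\Omega^n_{K/k}$. The polar divisor of $\omega_i$ is at most twice the sum of the polar divisors of the $g_{j,i}$, so it has bounded degree. By (ii), so does the divisor of zeros. The divisors $\dv(\omega_i)$ give integers $v_G(\omega)$.
\end{itemize}
We have $v_G(g\omega) = v_G(g) + v_G(\omega)$. Since $X_i$ is smooth at the generic point of $G_i$, we also have
\begin{equation}\label{eq:forms}
v_G(dg_1 \wedge \dots \wedge dg_n) \ge 0 \quad \text{whenever } v_G(g_j) \ge 0 \text{ for all } j.
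\end{equation}

\begin{lemma}\label{lem:divisorial}
There is a smooth projective variety $W$ over $k$ with function field $K$ such that every nontrivial $v_G$ has the form $e_G \ord_{D_G}$, for a prime divisor $D_G \subset W$ and an integer $e_G > 0$.
\end{lemma}

\begin{proof}
Let $W_0$ be any smooth projective model of $K$, and suppose that $v_G$ is nontrivial. Let $O_0$ be the local ring of its center on $W_0$. Inductively, let $O_{j+1}$ be the local ring of its center on the blow up of the closed point of $\Spec O_j$. Each $O_j$ is a local ring of a smooth variety. Hence $\Omega^n_{O_j/k}$ has a generator $\omega_j = dg_1 \wedge \dots \wedge dg_n$ with $g_1, \dots, g_n \in O_j$, and $v_G(\omega_j) \ge 0$ by \eqref{eq:forms}.

Suppose that $\dim O_j \ge 2$. Up to a unit of $O_{j+1}$, we have $\omega_j = z^{\dim O_j - 1}\omega_{j+1}$, where $z$ is an equation of the exceptional divisor. Since $v_G(z) \ge 1$,
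\[ v_G(\omega_j) \ge v_G(\omega_{j+1}) + 1. \]
So some $O_j$ has dimension one, and $v_G$ is a positive multiple of a divisorial valuation.

The same inequality shows that $v_G(\omega_0) \ge 1$ if the center of $v_G$ on $W_0$ is not a divisor. Cover $W_0$ by finitely many open sets on which the canonical sheaf is trivial, and choose a generator on each. Applying Lemma \ref{lem:finite} to these finitely many forms, we see that only finitely many $v_G$ have a center of codimension at least two on $W_0$. Let $W \to W_0$ be a smooth projective model that extracts the corresponding divisors.
\end{proof}

Call a prime divisor $D \subset W$ \emph{missing} if it is not of the form $D_G$. If $D$ is not missing, set
\[ c(D) = \min \{ c_G/e_G \mid D_G = D \}. \]
The minimum is over a finite set, by Lemma \ref{lem:finite} applied to a function that vanishes along $D$. Only finitely many $c_G$ are nonzero, so $\Delta = \sum c(D)D$, summed over the divisors that are not missing, is an effective $\Q$-divisor.

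If $\dv(g_i) + mL_i$ fails to be effective for almost all $i$, then choosing a component with negative coefficient for each $i$ gives a limit divisor with $v_G(g) + mc_G < 0$. This inequality never holds when $v_G$ is trivial. Thus \eqref{eq:R} becomes
\begin{equation}\label{eq:R2}
R_{[m]} = \{ g \in K \mid \ord_D(g) + mc(D) \ge 0 \text{ for every } D \text{ that is not missing} \}.
\end{equation}

\begin{lemma}\label{lem:missing}
Only finitely many prime divisors of $W$ are missing.
\end{lemma}

\begin{proof}
If $E$ is an effective $\Z$-divisor whose components are missing, then $H^0(W, \lfloor m\Delta \rfloor + mE) \subset R_{[m]}$ by \eqref{eq:R2}. Hence
\begin{equation}\label{eq:vol}
\vol(\Delta + E) \le V.
\end{equation}
The space $R_{[1]}$ is finite dimensional and generates $K$, so $\Delta + E_0$ is big for some such divisor $E_0$. Choose an ample $\Q$-divisor $H$ such that $\Delta + E_0 - H$ is effective.

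Suppose that more than $\rho(W)$ divisors are missing. Then there is a numerical equivalence $E^+ \equiv E^-$ between nonzero effective $\Z$-divisors whose components are missing, with no component in common. Let $\mu$ be the normalized blow up of the ideal $\calO(-E^+) + \calO(-E^-)$. Then $\mu^*E^\pm = P^\pm + Z$, where $Z$ is effective and exceptional, and $P^+$ and $P^-$ are disjoint effective Cartier divisors. As $P^+ \equiv P^-$, the divisor $P^+$ is nef. So for all $j > 0$,
\[ \vol(\Delta + E_0 + jE^+) \ge (\mu^*H + jP^+)^n \ge nj\, H^{n-1}\cdot E^+. \]
For large $j$ this contradicts \eqref{eq:vol}.
\end{proof}

From now on, let $E$ be the sum of the missing divisors. We have shown that
\begin{equation}\label{eq:R3}
R_{[m]} = H^0(W \setminus E, \lfloor m\Delta \rfloor) \quad \text{for all } m \ge 0.
\end{equation}

\subsection{Finite generation}

In the next lemma, it is important that the set of indices does not depend on $m$.

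\begin{lemma}\label{lem:inclusion}
For almost all $i$, the inclusion $H^0(W_i \setminus E_i, \lfloor m\Delta_i \rfloor) \subset R_{i,m}$ holds inside $\C(X_i)$ for every $m \ge 0$.
\end{lemma}

\begin{proof}
Suppose not. Then for almost all $i$ there are an integer $m_i$, a function $f_i \in H^0(W_i \setminus E_i, \lfloor m_i\Delta_i \rfloor)$, and a prime divisor $G_i$ that has negative coefficient in $\dv(f_i) + m_iL_i$. Let $G = (G_i)$. For almost all $i$,
\begin{equation}\label{eq:bad}
\ord_{G_i}(f_i) < -m_ic_G.
\end{equation}

Assume first that $v_G$ is nontrivial. Choose an affine open set $U \subset W \setminus E$ that meets $D_G$, meets no other component of $\Delta$, and on which $D_G$ has an equation $z$. The ring $\calO(U)$ has finitely many generators, and $v_G$ is nonnegative on them. So for almost all $i$, the valuation $\ord_{G_i}$ is nonnegative on the whole ring $\calO(U_i)$, and $\ord_{G_i}(z_i) = e_G$. Since $z_i^{\lfloor m_ic(D_G) \rfloor}f_i \in \calO(U_i)$, we get
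\[ \ord_{G_i}(f_i) \ge -m_i\, c(D_G)\, e_G \ge -m_ic_G, \]
contradicting \eqref{eq:bad}.

If $v_G$ is trivial, choose a nonempty affine open set $U$ disjoint from $E$ and $\Delta$. Then $f_i \in \calO(U_i)$, and the same argument gives $\ord_{G_i}(f_i) \ge 0$. This again contradicts \eqref{eq:bad}.
\end{proof}

\begin{lemma}\label{lem:fg}
The $k$-algebra $R$ is finitely generated.
\end{lemma}

\begin{proof}
Spread $W$ out to a smooth projective morphism $\calW \to \Spec \Lambda$, with $\Lambda \subset k$ smooth over $\Q$. We may assume that the components of $\Delta$ and $E$ extend to divisors that are flat over $\Lambda$, with geometrically integral and pairwise distinct fibers. We keep the same names for the extensions. Fix one index $i$ such that $t_i$ is defined and Lemma \ref{lem:inclusion} holds, and let $\mathfrak p = \ker t_i$.

By \eqref{eq:R3}, for each $m$ there is an integer $\nu_m \ge 0$ with $R_{[m]} = H^0(W, \lfloor m\Delta \rfloor + \nu_mE)$. Put
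\[ \calM_m = \calO_\calW(\lfloor m\Delta \rfloor + \nu_mE), \qquad \calR_m = H^0(\calW, \calM_m). \]
The finite $\Lambda$-module $\calR_m$ consists of the rational functions on $\calW$ that lie in $R_{[m]}$ and have poles only along divisors dominating $\Spec \Lambda$. So $\calR = \bigoplus \calR_m$ is a graded $\Lambda$-algebra, and $\calR \otimes_\Lambda k = R$ by flat base change.

By semicontinuity, $h^0(W_i, \calM_m) \ge h(m)$. By Lemma \ref{lem:inclusion}, $H^0(W_i, \calM_m)$ is contained in $R_{i,m}$, which has dimension $h(m)$. Hence these spaces are equal. In particular, the fiberwise $h^0$ of $\calM_m$ takes its generic value at $\mathfrak p$, so it is constant near $\mathfrak p$. Grauert's theorem gives $\calR_m \otimes_{t_i} \C = R_{i,m}$ for each $m$. Thus
\[ \calR \otimes_{t_i} \C = R_i \]
as graded rings.

The ring $R_i$ is generated in degrees at most some $b$, because $L_i$ is ample and $\Q$-Cartier. The same then holds for the fiber of $\calR$ over the residue field of $\mathfrak p$. By Nakayama's lemma, applied in each degree, the $\Lambda_{\mathfrak p}$-algebra $\calR_{\mathfrak p}$ is generated in degrees at most $b$. Hence so is $R = \calR_{\mathfrak p} \otimes_{\Lambda_{\mathfrak p}} k$.
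\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generation}]
By Lemma \ref{lem:fg}, we may apply Lemma \ref{lem:specialize} to $A = R$. For almost all $i$, the map $A_i \to R_i$ is an injection between rings with the same Hilbert function, so it is an isomorphism. Therefore infinitely many $R_i$ are generated in the same degrees as $R$.
\end{proof}

We can now combine this with Section \ref{sec:birational}.

\begin{theorem}\label{thm:admissible}
Fix $n$, $a$, $h$, and $\epsilon > 0$. The $a$-admissible polarized $n$-folds with Hilbert function $h$ on which every prime divisor has degree at least $\epsilon$ form a bounded family.
\end{theorem}

\begin{proof}
We have $\deg K_X \le aL^n$, since $aL - K_X$ is ample. By Theorem \ref{thm:bir}, after replacing $L$ by a fixed multiple, the conditions of Theorem \ref{thm:generation} hold for suitable constants. So the rings $R(X,L)$ are all quotients of a single weighted polynomial ring. Choose $m$ such that the $m$th Veronese subring of this polynomial ring is generated by its elements of degree $m$. Then $R(X,mL)$ is generated in degree one, so $mL$ is Cartier and very ample.
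\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If $mL$ is very ample and Cartier, then $m^{n-1}\deg G \ge 1$, so (a) implies (b). Conversely, after increasing $a$ we may assume that $h(a) > 0$. Every member of $\mathcal P$ is then $a$-admissible, and Theorem \ref{thm:admissible} applies. The last statement follows from Lemma \ref{lem:hilbert}(b).
\end{proof}

\section{Degrees of divisors on a degeneration}\label{sec:degrees}

A Weil divisor on the special fiber need not deform to the general fiber. We show that its degree can nevertheless be computed on an integral homology class coming from the general fiber.

\begin{proposition}\label{prop:integral}
Let $\calX \to T$ be a flat projective family of $n$-folds over a smooth pointed curve, with $n \ge 2$. Assume that $X = \calX_0$ is normal and that the other fibers are smooth. Let $\calL$ be a relatively ample $\Q$-Cartier $\Z$-divisor, and put $L = \calL|_X$. If $G$ is a Weil divisor on $X$ that is $\Q$-Cartier in codimension $3$, and $rG$ is Cartier in codimension $2$, then
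\[ r\, L^{n-1}\cdot G \in \Z. \]
\end{proposition}

\begin{proof}
After shrinking $T$, embed $\calX$ in $\PP^N \times T$ by a Cartier multiple $\ell\calL$. Let $\calS \subset \calV \subset \calX$ be the intersections of $\calX$ with $n-2$ and $n-3$ general hyperplanes of $\PP^N$, respectively. If $n = 2$, take $\calS = \calV = \calX$. By the hypotheses on $G$, the divisor $rG$ is Cartier near $\calS_0$, and $G$ is $\Q$-Cartier near $\calV_0$. So $G$ defines a class $[G] \in H^2(\calV_0,\Q)$, and the restriction of $r[G]$ to $\calS_0$ is integral.

Replace $T$ by a small disc around $0$. We may then assume that $\calS_t$ and $\calV_t$ are smooth for $t \ne 0$, and that the inclusions $\calS_0 \subset \calS$ and $\calV_0 \subset \calV$ are homotopy equivalences. Fix $t \ne 0$. By the Lefschetz hyperplane theorem, in the sequence
\[ H_2(\calS_t,\Z) \to H_2(\calV_t,\Z) \to H_2(\calX_t,\Z) \]
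the first map is surjective and the second is an isomorphism.

Since $\calX_t$ is smooth, $\calL_t$ is Cartier, and $\lambda = c_1(\calL_t)^{n-1} \cap [\calX_t]$ is an integral class. Lift it to $\gamma \in H_2(\calS_t,\Z)$. Both $\ell^{n-2}\gamma$ and $c_1(\calL) \cap [\calS_t]$ map to $\ell^{n-2}\lambda$, so they agree in $H_2(\calV_t,\Q)$.

Let $\gamma_0$ be the image of $\gamma$ in $H_2(\calS,\Z) = H_2(\calS_0,\Z)$. The fibers $\calS_t$ and $\calS_0$ are homologous in $\calS$, so
\[ \ell^{n-2}\gamma_0 = c_1(L) \cap [\calS_0] \quad \text{in } H_2(\calV,\Q) = H_2(\calV_0,\Q). \]
Pairing with $[G]$ gives
\[ \ell^{n-2}\langle [G], \gamma_0 \rangle = G \cdot L \cdot \calS_0 = \ell^{n-2}\, L^{n-1}\cdot G. \]
Since $\langle r[G], \gamma_0 \rangle$ is an integer, the result follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:index}]
In each case of Theorem \ref{thm:main}, every Weil divisor is Cartier in codimension $2$ and $\Q$-Cartier in codimension $3$, and we set $r = 1$. For both theorems, Proposition \ref{prop:integral} with $\calL = -K_\calX$ gives $(-K_X)^{n-1}\cdot G \ge 1/r$ for every prime divisor $G$. By Lemma \ref{lem:hilbert}, the pairs $(X,-K_X)$ are $a$-admissible for a fixed $a$ and have finitely many Hilbert functions. Theorem \ref{thm:admissible} completes the proof.
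\end{proof}

\section{Degenerations of $\PP^n$}\label{sec:Pn}

Let $X$ be a log canonical degeneration of $\PP^n$. By Tsen's theorem, the generic fiber of $\calX \to T$ is a projective space. Let $\calL$ be the closure of a hyperplane in it, and put $L = \calL|_X$. All fibers are integral, so after shrinking $T$ we have $K_\calX \sim -(n+1)\calL$. By Lemma \ref{lem:hilbert}(a),
\begin{equation}\label{eq:Pn}
h^0(X,mL) = \binom{m+n}{n} \quad \text{for } m \ge 0, \qquad L^n = 1.
\end{equation}
In this section, degrees on $X$ are taken with respect to $L$.

\subsection{Smooth limits of hypersurfaces}

Following \cite{dev}, an \emph{H-stable limit} of smooth hypersurfaces of degree $d$ in $\PP^n$ is the special fiber $(X,D)$ of a family $(\calX,\calD) \to T$ with the following properties. The other fibers consist of $\PP^n$ and a smooth hypersurface of degree $d$. The divisors $K_\calX$ and $\calD$ are $\Q$-Cartier, and $dK_X + (n+1)D \sim 0$. Finally, for small $\delta > 0$, the pair $(X, (\frac{n+1}{d} + \delta)D)$ is semi log canonical with ample log canonical divisor. In particular, $-K_X$ and $D$ are ample, and $X$ is smooth at the generic points of $D$. The variety $X$ is not assumed to be normal.

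\begin{lemma}\label{lem:cartier}
If $D$ is smooth, then $D$ is Cartier and $X$ is normal with isolated singularities.
\end{lemma}

\begin{proof}
As in Lemma \ref{lem:hilbert}, inversion of adjunction shows that $\calX$ is klt. So $\calO_\calD$ is Cohen--Macaulay \cite[Corollary 5.25]{km}. The special fiber of $\calD \to T$ therefore has no embedded points and equals $D$. Hence $\calD$ is smooth. Moreover, $\calX$ is smooth at every codimension one point of $\calD$.

Let $p: \calX' \to \calX$ be the local index one cover of $\calD$ at a point $z \in D$. It has a single point over $z$, and it is \'etale wherever $\calD$ is Cartier. The variety $\calX'$ is klt, so the Cartier divisor $\calD' = p^*\calD$ is Cohen--Macaulay. The map $\calD' \to \calD$ is \'etale in codimension one. Thus $\calD'$ is normal, and the map is \'etale by purity of the branch locus. There is only one point over $z$, so $p$ has degree one and $\calD$ is Cartier.

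It follows that $X$ is smooth along $D$. Since $D$ is ample, the singular locus of $X$ is finite, and $X$ is normal by Serre's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smoothlimits}]
By Lemma \ref{lem:cartier} and Theorem \ref{thm:main}(c), there is an $m$ depending only on $n$ such that $mK_X$ is Cartier. Put $N = m(n+1)$, so that $NL$ is Cartier. After shrinking $T$, we have $\calD \sim d\calL$, so $dL$ is Cartier as well. If $d$ is prime to $N$, then $L$ is Cartier. A variety with an ample Cartier divisor satisfying $L^n = 1$ and $h^0(L) = n+1$ is $\PP^n$ with its hyperplane class \cite{fujita}. The theorem now follows from \eqref{eq:Pn}.
\end{proof}

\subsection{Degenerations of $\PP^3$}

\begin{proof}[Proof of Theorem \ref{thm:P3}]
We first show that $\Cl(X) = \Z L$. By \cite[Section 4]{hope}, $X$ has Picard number one. A Weil divisor $G$ is therefore numerically equivalent to $eL$, where $e = \deg G$ is an integer by Proposition \ref{prop:integral}. As $X$ is a klt Fano variety, $G - eL$ is torsion. A general member of a very ample multiple of $L$ avoids the singular points and deforms to a smooth surface in $\PP^3$, so it is simply connected. By the Lefschetz theorem for quasi-projective varieties \cite[Part II, 5.1]{gm}, the smooth locus of $X$ is simply connected. Hence $G \sim eL$.

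It follows that $A = R(X,L)$ is a unique factorization domain in which every nonzero element of degree one is prime. Let $x_0, \dots, x_3$ be a basis of $H^0(X,L)$. If these elements are algebraically independent, then $A = \C[x_0,\dots,x_3]$ by \eqref{eq:Pn}, and we are done. The image of $\phi_1$ cannot be a curve: it would have degree at least $3$, and a general member of $|L|$ would be reducible. So assume that the image is a surface $(q = 0)$, with $q$ irreducible of degree $m \ge 2$. By \eqref{eq:Pn}, the map $\C[x_0,\dots,x_3] \to A$ is bijective in degrees less than $m$.

If $m \le 3$, the surface contains a line, so we may write $q = x_0f + x_1g$. In $A$, the prime $x_1$ then divides $f$. As $\deg f < m$, it also divides $f$ in the polynomial ring. This contradicts the irreducibility of $q$.

Suppose that $m \ge 4$. The partial derivatives $\partial_jq$ have degree less than $m$. A common factor of them in $A$ would therefore be a common factor in the polynomial ring, and it would divide $q$ by Euler's formula. So the sections $\partial_jq$ have no common divisorial zero on $X$. Consider the pullback to $X$ of the nonzero rational $2$-form
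\[ x_0^{m-4}\, \frac{x_1\, dx_2 \wedge dx_3 - x_2\, dx_1 \wedge dx_3 + x_3\, dx_1 \wedge dx_2}{\partial_0q} \]
on the surface. This residue form has an analogous expression with denominator $\partial_jq$ for each $j$. Its pullback is thus regular in codimension one, and is a nonzero reflexive $2$-form on $X$. But $X$ is klt and rationally connected \cite{zhang}, so it has no such form \cite[Theorem 5.1]{gkkp}.
\end{proof}

\subsection{Examples}

We end with three unbounded families, each of which violates a different hypothesis.

\begin{example}
Let $\alpha \le \beta \le \gamma$ be a Markov triple. The $n$-fold $\PP(\alpha^2,\beta^2,\gamma^2,\alpha\beta\gamma,\dots,\alpha\beta\gamma)$ is a $\Q$-factorial klt degeneration of $\PP^n$ \cite{hp, dev, dlt}. Here $L = \calO(\alpha\beta\gamma)$, and the first coordinate hyperplane has degree $\alpha/(\beta\gamma)$. This tends to zero, as Theorem \ref{thm:criterion} requires of some divisor. For $n \ge 3$, there is a transversal $A_{\gamma-1}$ singularity in codimension two. So in Theorem \ref{thm:index} it is not enough to bound the index of $K_X$ in codimension two.
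\end{example}

\begin{example}
Let $(q = 0) \subset \PP^n$ be a smooth hypersurface of degree $d \ge 2$, with $n \ge 4$. The family $(q = ty) \subset \PP(1^{n+1},d) \times \mathbb A^1_t$ degenerates $\PP^n$ to a cone with a single singular point, which is log canonical exactly when $d \le n+1$. These cones satisfy \eqref{eq:Pn}, and all of their divisors have integral degree. However, $\phi_m$ is not generically finite for $m < d$. So the assumptions on singularities in Theorems \ref{thm:main}--\ref{thm:birational} cannot be replaced by normality.
\end{example}

\begin{example}
For $n \ge 3$ and $e \ge 2$, let
\[ X_e = \big(x_0y = f_{e+1}(x_1,\dots,x_n)\big) \subset \PP(1^{n+1},e), \]
where $f_{e+1}$ is a general form of degree $e+1$. The only singularity has type $\frac1e(1,\dots,1)$, so the $X_e$ are klt and unbounded. The class group is generated by $\calO(1)$, and $-K_{X_e} = \calO(n)$ has volume $n^n(1 + \frac1e)$. Thus the volumes are bounded above and the degrees of prime divisors are bounded below. In Theorem \ref{thm:criterion}, therefore, fixing the Hilbert function cannot be weakened to bounding the volume.
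\end{example}

The condition in codimension three is used only in Proposition \ref{prop:integral}. It excludes some threefolds with isolated singularities, such as the degeneration $X_{26}$ of $\PP^3$ in \cite{dev}, and we do not know whether it is needed for boundedness.

\begin{question}
Are the klt degenerations of Fano threefolds with isolated singularities bounded, without assuming $\Q$-factoriality?
\end{question}

By Theorem \ref{thm:criterion} and Proposition \ref{prop:integral}, this is equivalent to a positive lower bound for the degrees of the prime divisors that are not $\Q$-Cartier.

\begin{thebibliography}{GKKP11}

\bibitem[ADL23]{adl} K. Ascher, K. DeVleming, and Y. Liu, \emph{K-stability and birational models of moduli of quartic K3 surfaces}, Invent. Math. \textbf{232} (2023).

\bibitem[Bir19]{birkar} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

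\bibitem[Bir21]{bab} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[DeV19]{dev} K. DeVleming, \emph{Moduli of surfaces in $\PP^3$}, arXiv preprint (2019); Compos. Math. \textbf{158} (2022).

\bibitem[dFM09]{dfm} T. de Fernex and M. Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[DLT26]{dlt} K. DeVleming, J. Li, and S. Torres, \emph{Weighted projective degenerations of $\PP^n$}, arXiv:2606.21660.

\bibitem[DS24]{ds} K. DeVleming and D. Stapleton, \emph{Smooth limits of plane curves of prime degree and Markov numbers}, J. \'Ec. polytech. Math. \textbf{11} (2024).

\bibitem[Fuj90]{fujita} T. Fujita, \emph{Classification theories of polarized varieties}, Cambridge University Press, 1990.

\bibitem[GKKP11]{gkkp} D. Greb, S. Kebekus, S. Kov\'acs, and T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011).

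\bibitem[GM88]{gm} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[Hac04]{hacking} P. Hacking, \emph{Compact moduli of plane curves}, Duke Math. J. \textbf{124} (2004).

\bibitem[HP10]{hp} P. Hacking and Y. Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. \textbf{146} (2010).

\bibitem[HP24]{hope} A. H\"oring and T. Peternell, \emph{Klt degenerations of projective spaces}, arXiv:2403.05250.

\bibitem[Jia20]{jiang} C. Jiang, \emph{Boundedness of $\Q$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[K$^+$92]{flips} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem[KM98]{km} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

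\bibitem[KMM92]{kmm} J. Koll\'ar, Y. Miyaoka, and S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992).

\bibitem[Kol85]{kol85} J. Koll\'ar, \emph{Toward moduli of singular varieties}, Compos. Math. \textbf{56} (1985).

\bibitem[Kol13]{kollar} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[Man91]{manetti} M. Manetti, \emph{Normal degenerations of the complex projective plane}, J. Reine Angew. Math. \textbf{419} (1991).

\bibitem[Mat72]{mat72} T. Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. \textbf{94} (1972).

\bibitem[Mat86]{mat86} T. Matsusaka, \emph{On polarized normal varieties, I}, Nagoya Math. J. \textbf{104} (1986).

\bibitem[Mor75]{mori} S. Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975).

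\bibitem[OS20]{os} J. C. Ottem and S. Schreieder, \emph{On deformations of quintic and septic hypersurfaces}, J. Math. Pures Appl. \textbf{135} (2020).

\bibitem[vdDS84]{vdds} L. van den Dries and K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984).

\bibitem[Zha06]{zhang} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006).

\end{thebibliography}

\end{document}
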